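\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheoremstyle{sc}{\smallskipamount}{\smallskipamount}{\slshape}{}{\scshape}{.}{ }{}
\theoremstyle{sc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{problem}{Problem}
\newtheorem*{thmKS}{Theorem KS}
\newtheorem*{thmJS}{Theorem JS}
\newtheorem*{thmT}{Theorem T}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\zp{{\mathbb Z}_+}
\def\RR{{\cal R}}
\def\BB{{\cal B}}
\def\MM{{\cal M}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{On the unbounded Kleinecke--Shirokov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a derivation on a complex Banach algebra, not assumed to
be continuous. It is shown that $Da$ is quasinilpotent whenever $a$
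commutes with $Da$. This confirms the unbounded Kleinecke--Shirokov
conjecture, which was known for $a$ in the Jacobson radical. The
argument includes a short proof of Thomas's theorem that a derivation
on a commutative Banach algebra maps into the radical. It also
verifies the noncommutative Singer--Wermer conjecture for the
unitization of any radical Banach algebra $R$ which has an element
$v$ with $vR$ and $Rv$ dense in $R$.
\end{abstract}

\section{Introduction}

Throughout, the scalars are complex and $\zp=\{0,1,2,\dots\}$. A
{\it derivation} on an algebra $A$ is a linear map $D:A\to A$
satisfying $D(xy)=(Dx)y+x(Dy)$. When $A$ is a Banach algebra, {\bf no
continuity of $D$ is required}. An element $x$ of a Banach algebra is
{\it quasinilpotent} if $\|x^n\|^{1/n}\to0$. The following theorem is
due to Kleinecke \cite{kl} and Shirokov \cite{shi}.

\begin{thmKS}
If $S$ and $T$ are bounded operators on a Banach space and $ST-TS$
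commutes with $T$, then $ST-TS$ is quasinilpotent.
\end{thmKS}

Take for $S$ a bounded derivation $D$ and for $T$ the left
multiplication by $a$. We find that $Da$ is quasinilpotent as soon as
it commutes with $a$. The {\it unbounded Kleinecke--Shirokov
conjecture} asserts that boundedness of $D$ is superfluous here, see
Mathieu's survey \cite{mat} and Thomas \cite{th08}.

\begin{question}
Let $D$ be a derivation on a Banach algebra $A$ and let $a\in A$
commute with $Da$. Must $Da$ be quasinilpotent?
\end{question}

For commutative $A$ this is the conjecture of Singer and Wermer
\cite{sw}, which Thomas \cite{th88} proved in 1988 after a reduction
by Johnson \cite{joh}. A positive answer in general would follow from
the noncommutative Singer--Wermer conjecture, according to which every
derivation on a Banach algebra leaves all primitive ideals invariant.
Thomas \cite{th93} reduced the latter to the statement that every
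derivation on the unitization $R^\#$ of a radical Banach algebra $R$
maps into $R$. He also proved in \cite{th93} that $D^2a=0$ forces
$Da$ to be quasinilpotent. The strongest result on Question~1 known
to us is in his preprint \cite{th08}, where the answer is shown to be
positive if $a$ belongs to the Jacobson radical of $A$. Further
background can be found in \cite{dal,vil}. We answer Question~1 in
full.

\begin{theorem}\label{main}
Let $D$ be a derivation on a Banach algebra $A$ and let $a\in A$
commute with $Da$. Then $Da$ is quasinilpotent.
\end{theorem}

\begin{corollary}\label{comm}
Let $D$ be a derivation on a Banach algebra $A$ and let $B$ be a
commutative subalgebra of $A$, closed or not, with $D(B)\subseteq B$.
Then all elements of $D(B)$ are quasinilpotent.
\end{corollary}

The case $B=A$ is the theorem of \cite{th88}. We use neither that
theorem nor the results of \cite{th08}. Theorem~\ref{main} is derived
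from the next statement, in which nothing is assumed to commute.

\begin{theorem}\label{tech}
Let $A$ be a unital Banach algebra whose invertible elements are
dense, $D$ be a derivation on $A$ and $k\in\zp$. Suppose that
$v\in A$ is quasinilpotent and
\begin{equation}\label{hyp}
D^iv\in\overline{v^2A}\cap\overline{Av^2}\quad\text{for}\ \ 0\leq i\leq k.
\end{equation}
Then $gA+(Dg)A+{\dots}+(D^kg)A\neq A$ for every $g\in\overline{vA}$.
\end{theorem}

We do not settle the noncommutative Singer--Wermer conjecture, but
Theorem~\ref{tech} yields the following case of it.

\begin{theorem}\label{ncsw}
Let $R$ be a radical Banach algebra, $D$ be a derivation on $R^\#$
and $I\subseteq R$ be a closed two-sided ideal. Suppose that $uI$ and
$Iu$ are dense in $I$ for some $u\in I$. Then $D^k(I)\subseteq R$ for
all $k\in\zp$. In particular, if $uR$ and $Ru$ are dense in $R$ for
some $u\in R$, then $D(R^\#)\subseteq R$.
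\end{theorem}

\begin{proof}
The invertible elements of $A=R^\#$ form the dense set
$A\setminus R$. Fix $k$ and put $v=u^{k+1}$. Then
$\overline{vA}=\overline{v^2A}=\overline{Av^2}=I$. For $i\leq k$ each
term in the Leibniz expansion of $D^iv$ retains a factor $u$, so
$D^iv\in I$. By Theorem~\ref{tech}, $D^kg$ is non-invertible for each
$g\in I$, that is, $D^kg\in R$. The last assertion follows since
$D1=0$.
\end{proof}

Our approach has a parallel in Shkarin's work \cite{shk} on algebraic
similarity. An operator $T$ on a Banach space $X$ satisfies the {\it
closed finite descent condition} if
$\overline{T^m(X)}=\overline{T^{m+1}(X)}$ for some $m$; for elements
of Banach algebras the notion goes back to Allan \cite{all}. It is
proved in \cite[Theorem~5.8]{shk} that for bounded injective $T$ this
topological condition is equivalent to an algebraic one, called
tameness: every formal series $\sum T^nx_n$ is the $T$-adic expansion
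of some vector. The mechanism is a dichotomy. If the closures of the
ranges keep decreasing, the coefficients of such expansions obey norm
estimates. If they stabilize, the coefficients can be prescribed with
no regard to the norm.

Both sides of this dichotomy have analogues here. In a counterexample to
Theorem~\ref{main}, left multiplication by $a$ would essentially
satisfy the algebraic relation $ST-TS=I$, and we show that this forces
closed finite descent. Once $v$ has dense range on an ideal containing
$g$, the constant term $r(0)$ of a rational function $r$ can be made
arbitrarily large while finitely many of the vectors $r(v)^jg$ hardly
move. The remaining step is nonlinear. We apply the Baire theorem to
the closure of the set of such tuples of vectors, and show that bounds
on the derivatives of nearby tuples impose a bound on $r(0)$. This
takes the place of the recalcitrant systems of \cite{th88}. It is
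reminiscent of Seidenberg's study \cite{sei} of derivations and
integral closure.

Section~2 derives closed finite descent from the relation $ST-TS=I$.
Section~3 contains the lemmas on rational multipliers, from which
Theorem~\ref{tech} is obtained in Section~4. Theorem~\ref{main} is
proved in Section~5, and Section~6 collects remarks and an open
problem.

\section{Closed descent and the relation $ST-TS=I$}

The arguments of this section are adaptations of known ones. The
gliding hump in Lemma~\ref{hump} is the standard device of automatic
continuity theory \cite{dal,sin}, and the passage to a quotient in
Proposition~\ref{dense} is modelled on \cite{th93}. We shall use the
closed graph theorem in the following form.

\begin{itemize}
\item[{\bf (G)}] Let $U:X\to Y$ be a linear map between Banach spaces
and let $V_j$ be bounded operators from $Y$ to Banach spaces, whose
kernels have zero intersection. If each $V_jU$ is bounded, then $U$ is
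bounded.
\end{itemize}

In the next two statements $T$ is a bounded operator on a Banach space
$X$, and $S:X\to X$ is a linear map, possibly unbounded, such that
$ST-TS=I$. By induction,
\begin{equation}\label{weyl}
S^kT^n=\sum_{i=0}^{\min\{k,n\}}\binom ki\frac{n!}{(n-i)!}\,T^{n-i}S^{k-i}
\quad\text{for}\ \ k,n\in\zp.
\end{equation}
Put
$$
X_\infty=\bigcap_{n=0}^\infty\overline{T^n(X)}
$$
and let $Q:X\to X/X_\infty$ and $Q_n:X\to X/\overline{T^n(X)}$ be the
quotient maps. Since $T(X_\infty)\subseteq X_\infty$, $T$ induces a
bounded operator on $X/X_\infty$.

\begin{lemma}\label{hump}
For each $k\in\zp$, the map $QT^pS^k$ is bounded for all sufficiently
large $p$.
\end{lemma}

\begin{proof}
We first show that there is $m$ such that $Q_nS^kT^m$ is bounded for
every $n$. If not, we can choose $m_1<m_2<\dots$ and $n_1,n_2,\dots$
such that $Q_{n_j}S^kT^{m_j}$ is unbounded and $m_{j+1}\geq n_j+k$ for
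each $j$. Choose $x_j\in X$ successively so that
$$
\|x_j\|\leq2^{-j}(1+\|T\|)^{-m_j}\quad\text{and}\quad
\|Q_{n_j}S^kT^{m_j}x_j\|\geq j+\Bigl\|\sum_{i<j}S^kT^{m_i}x_i\Bigr\|,
$$
and let $x=\sum_jT^{m_j}x_j$. The tail $\sum_{i>j}T^{m_i}x_i$ belongs
to $T^{m_{j+1}}(X)$, and $Q_{n_j}S^k$ vanishes on this space by
(\ref{weyl}). Hence $\|S^kx\|\geq\|Q_{n_j}S^kx\|\geq j$ for all $j$,
which is absurd.

So $m$ exists, and $QS^kT^m$ is bounded by (G). Consequently
$QT^pS^kT^m$ is bounded for every $p$. By (\ref{weyl}), this map is
the sum of $QT^{p+m}S^k$ and a linear combination of the maps
$QT^{p+m-i}S^{k-i}$ with $1\leq i\leq\min\{k,m\}$. The lemma follows
by induction on $k$.
\end{proof}

\begin{proposition}\label{dense}
The union of the increasing sequence of closed subspaces
$Y_p=T^{-p}(X_\infty)$ is dense in $X$.
\end{proposition}

\begin{proof}
Let $Y$ be the closure of the union and let $\pi:X\to X/Y$ be the
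quotient map. Clearly $T(Y)\subseteq Y$. The operator $T^p$ induces a
bounded injective map $X/Y_p\to X/X_\infty$. By Lemma~\ref{hump} and
(G), for each $k$ the composition of $S^k$ with the quotient map
$X\to X/Y_p$ is bounded when $p$ is large. Hence all the maps
$\pi S^k$ are bounded, and
$$
K=\bigcap_{k=0}^\infty\ker\pi S^k
$$
is a closed subspace of $Y$. It is invariant under $S$. It is also
invariant under $T$, because $S^kT=TS^k+kS^{k-1}$.

Let $\widetilde S$ and $\widetilde T$ be the induced maps on $X/K$.
The maps $\pi S^k$ induce bounded operators $V_k:X/K\to X/Y$, whose
kernels have zero intersection, and $V_k\widetilde S=V_{k+1}$. By (G),
$\widetilde S$ is bounded. Since
$\widetilde S\widetilde T-\widetilde T\widetilde S=I$, Theorem~KS
shows that $X/K=\{0\}$. Thus $Y=X$.
\end{proof}

\begin{corollary}\label{descent}
Let $D$ be a derivation on a unital Banach algebra $A$ and let
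$z\in A$. Suppose that $c=Dz$ is invertible and commutes with $z$.
Then there is $m\geq1$ such that
$$
z^m\in\overline{z^nA}\cap\overline{Az^n}\quad\text{for all}\ \ n\in\zp.
$$
\end{corollary}

\begin{proof}
Let $X=A$, $Tx=zx$ and $Sx=c^{-1}Dx$. Then
$STx=c^{-1}(cx+zDx)=x+TSx$. Each $Y_p$ is a right ideal, so by
Proposition~\ref{dense} their union is a dense right ideal of $A$.
It therefore contains $1$. This means that
$z^m\in\bigcap_n\overline{z^nA}$ for all large $m$. The same reasoning
in the opposite algebra deals with the left ideals.
\end{proof}

\section{Auxiliary results}

In this section $A$, $D$, $k$ and $v$ are as in Theorem~\ref{tech},
and $v\neq0$. We write
$$
n=k+1,\qquad J=\overline{vA},\qquad L=\overline{Av}.
$$
By (\ref{hyp}) with $i=0$, we have $v^p\in\overline{v^{p+1}A}$ and
$v^p\in\overline{Av^{p+1}}$ for $p\geq1$. Hence
\begin{equation}\label{JL}
J=\overline{v^pA}\quad\text{and}\quad L=\overline{Av^p}
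\quad\text{for all}\ \ p\geq1.
\end{equation}
Moreover, (\ref{hyp}) and the Leibniz formula give
\begin{equation}\label{DJL}
D^iv\in L\quad\text{and}\quad D^i(vA)\subseteq J
\quad\text{for}\ \ 0\leq i\leq k.
\end{equation}

\subsection{Sequences with bounded derivatives}

We apply the algebraic operations and $D$ to sequences in $A$
termwise, and identify the elements of $A$ with constant sequences.
For a sequence $x$, the notation $x\to a$ refers to convergence in
norm. Let $\BB$ be the set of sequences $x$ such that
$x,Dx,\dots,D^kx$ are bounded. By the Leibniz formula, $\BB$ is an
algebra containing $A$. For $0\leq p\leq n$ put
$$
\MM_p=\{x\in\BB:\ yD^ix\to0\ \ \text{for all}\ y\in L\
\text{and}\ 0\leq i<p\}.
$$
In particular, $\MM_0=\BB$.

\begin{lemma}\label{leib}
Let $0\leq p\leq k$, $f\in\BB$ and $x\in\MM_p$. Then $D^i(fvx)\to0$
for $i<p$, and $D^p(fvx)-fvD^px\to0$.
\end{lemma}

\begin{proof}
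For $i\leq p$,
$$
D^i(fvx)=\sum_{a+b+c=i}\frac{i!}{a!\,b!\,c!}\,(D^af)(D^bv)(D^cx).
$$
The sequences $D^af$ are bounded, and $D^bv\in L$ by (\ref{DJL}). So
every term with $c<p$ tends to zero. The only other term is $fvD^px$,
which occurs for $i=p$.
\end{proof}

\begin{lemma}\label{step}
Let $0\leq p\leq k$, $x\in\MM_p$ and $x',e,h\in\BB$. Suppose that
$e\to0$, that $h\to uv$ for an invertible $u\in A$, and that
$$
hvx'=evx.
$$
Then $x'\in\MM_{p+1}$.
\end{lemma}

\begin{proof}
Since $e\to0$ and $D^px$ is bounded, Lemma~\ref{leib} shows that
$D^i(evx)\to0$ for $i\leq p$. Thus $D^i(hvx')\to0$ for $i\leq p$.

We have $x'\in\MM_0$. Assume that $x'\in\MM_q$ for some $q\leq p$. By
Lemma~\ref{leib}, $D^q(hvx')-hvD^qx'\to0$, and hence $hvD^qx'\to0$.
The sequence $D^qx'$ is bounded, so $uv^2D^qx'\to0$. The set
$Auv^2=Av^2$ is dense in $L$ by (\ref{JL}). Using boundedness once
more, we get $yD^qx'\to0$ for all $y\in L$. Hence $x'\in\MM_{q+1}$,
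and the lemma follows by induction on $q$.
\end{proof}

\subsection{Rational multipliers}

As in \cite{shk}, $\RR_+$ denotes the algebra of rational functions
with no pole at $0$. Since $v$ is quasinilpotent, $r(v)$ is defined
for $r\in\RR_+$. We have $r(v)-r(0)\in vA$, and $r(v)$ is invertible
if $r(0)\neq0$.

By a {\it triple} we mean $(r,g,h)$, where $r\in\RR_+$, $r(0)\neq0$,
$g\in J$ and $h\in L$. To a triple we assign the point
$$
\Phi(r,g,h)=(g,\,wg,\,w^2g,\,\dots,\,w^ng,\,h,\,hw)\in A^{n+3},
\quad\text{where}\ \ w=r(v).
$$
For fixed $r$, this point depends continuously on $g$ and $h$. Let
$\Omega$ be the closure in $A^{n+3}$ of the set of all points
$\Phi(r,g,h)$. The points of $\Omega$ are written as
$(s_0,\dots,s_n,h_0,h_1)$. They satisfy
\begin{equation}\label{rel}
h_0\,\rho(v)\,s_{j+1}=h_1\,\rho(v)\,s_j
\quad\text{for}\ \ \rho\in\RR_+\ \ \text{and}\ \ 0\leq j<n.
\end{equation}
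Indeed, these equations define a closed set, and they hold at
$\Phi(r,g,h)$ because $w$ commutes with $\rho(v)$.

Given $C>0$, we call a triple $(r,g,h)$ {\it $C$-large} if
$|r(0)|\geq C$ and $h=uv$ for some invertible $u\in A$.

\begin{lemma}\label{large}
For every $C>0$, the points $\Phi(r,g,h)$ coming from $C$-large
triples are dense in $\Omega$.
\end{lemma}

\begin{proof}
By (\ref{JL}) and the density of the invertible elements, it is enough
to approximate the points $\Phi(r,g,h)$ with $g=v^{n+1}x$ and
$h=uv^2$, where $x\in A$ and $u$ is invertible. Fix $\mu>0$ such that
$\mu|r(0)|\geq C$. For $\delta>0$ let
$$
r_\delta(t)=r(t)\,\frac{t+\mu\delta}{t+\delta},\qquad
g_\delta=v(v+\delta)^nx,\qquad h_\delta=u(v+\delta)v.
$$
Since $r_\delta(0)=\mu r(0)$ and $u(v+\delta)$ is invertible, the
triple $(r_\delta,g_\delta,h_\delta)$ is $C$-large. Put $w=r(v)$ and
$w_\delta=r_\delta(v)$. Then
$$
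w_\delta^jg_\delta=w^j(v+\mu\delta)^j(v+\delta)^{n-j}vx
\quad(0\leq j\leq n),\qquad
h_\delta w_\delta=uv(v+\mu\delta)w.
$$
As $\delta\to0$, these elements tend to $w^jg$ and $hw$ respectively,
while $h_\delta\to h$.
\end{proof}

For a positive integer $N$, let $\Omega_N$ be the set of points
$(s_0,\dots,s_n,h_0,h_1)\in\Omega$ with the following two properties.
\begin{itemize}
\item[{\bf (B1)}] The elements $D^is_j$, $D^ih_0$ and $D^ih_1$ have
norm at most $N$ for $0\leq i\leq k$ and $0\leq j\leq n$.
\item[{\bf (B2)}] There are $y_0,\dots,y_k\in A$ of norm at most $N$
such that $\sum\limits_{i=0}^k(D^is_0)y_i=1$.
\end{itemize}

\begin{lemma}\label{key}
Let $C_N=2^{n+2}nN^2$. If the triple $(r,g,h)$ is $C_N$-large, then
$\Phi(r,g,h)\notin\overline{\Omega_N}$.
\end{lemma}

\begin{proof}
Put $w=r(v)$ and $\lambda=r(0)$. Assume that a sequence of points of
$\Omega_N$ converges to $\Phi(r,g,h)$. In the rest of the proof
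$s_0,\dots,s_n,h_0,h_1$ denote the sequences formed by the coordinates
of these points, and $y_0,\dots,y_k$ denote the sequences supplied by
(B2). By (B1), $s_j$, $h_0$ and $h_1$ belong to $\BB$. Furthermore,
$h_0\to h=uv$ with $u$ invertible, and $h_1\to hw$. Hence the sequence
$$
e=h_0-h_1w^{-1}
$$
belongs to $\BB$ and tends to zero. Define $x_p\in\BB$ by
$$
x_p=\sum_{j=0}^p(-1)^j\binom pj\,w^{-j}s_j,\qquad 0\leq p\leq n.
$$
For $p<n$ we have
$$
x_{p+1}=x_p-\sum_{j=0}^p(-1)^j\binom pj\,w^{-j-1}s_{j+1}.
$$
By (\ref{rel}), $h_0vw^{-j-1}s_{j+1}=h_1vw^{-j-1}s_j$. Therefore
$$
h_0vx_{p+1}=h_0vx_p-h_1w^{-1}vx_p=evx_p.
$$
Starting from $x_0\in\MM_0$ and applying Lemma~\ref{step} $n$ times,
we obtain $x_n\in\MM_n$. Since $v^p\in L$ for $p\geq1$ and the
sequences $y_i$ are bounded, it follows that
\begin{equation}\label{null}
v^p\sum_{i=0}^k(D^ix_n)y_i\to0\quad\text{for every}\ \ p\geq1.
\end{equation}

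We now compute the sum in (\ref{null}). Write
$w^{-j}=\lambda^{-j}+b_j$, where $b_j\in vA$. By (B2),
$$
\sum_{i=0}^k(D^ix_n)y_i=1+\alpha_1+\gamma,
$$
where
$$
\alpha_1=\sum_{i=0}^k\sum_{j=1}^n(-1)^j\binom nj\lambda^{-j}(D^is_j)y_i,
\qquad
\gamma=\sum_{i=0}^k\sum_{j=1}^n(-1)^j\binom nj\bigl(D^i(b_js_j)\bigr)y_i.
$$
Each term of the sequence $\alpha_1$ has norm at most
$n2^nN^2/|\lambda|\leq1/4$. By the Leibniz formula, $\gamma$ is a
finite sum of products of the form $(D^qb_j)\beta'$, where $q\leq k$
and $\beta'$ is a bounded sequence. The fixed elements $D^qb_j$ belong
to $J=\overline{vA}$ by (\ref{DJL}). Approximating them closely enough
by elements of $vA$, we can write $\gamma=\alpha_2+v\beta$, where all
terms of $\alpha_2$ have norm at most $1/4$ and $\beta$ is a bounded
sequence. Let $M$ be a bound for the norms of the terms of $\beta$.

Now (\ref{null}) reads $v^p+v^p(\alpha_1+\alpha_2)+v^{p+1}\beta\to0$.
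Hence $\|v^p\|\leq\frac12\|v^p\|+M\|v^{p+1}\|$, that is,
$\|v^p\|\leq2M\|v^{p+1}\|$ for every $p\geq1$. Consequently
$$
\|v\|\leq(2M)^p\|v^{p+1}\|\quad\text{for all}\ \ p\geq1.
$$
The right-hand side tends to zero because $v$ is quasinilpotent. Thus
$v=0$, contrary to our assumption.
\end{proof}

\section{Proof of Theorem~\ref{tech}}

Suppose that the conclusion fails. Then there are
$g_*\in\overline{vA}$ and $y_0,\dots,y_k\in A$ such that
$$
\sum_{i=0}^k(D^ig_*)y_i=1.
$$
In particular $v\neq0$, so the notation and results of Section~3 are
available.

Let $Z_0\subseteq\Omega^{\zp}$ be the set of all families
\begin{equation}\label{fam}
\bigl(\Phi(r_q,\,g+qg_*,\,h_q)\bigr)_{q\in\zp},
\end{equation}
where $g\in J$ and, for each $q$, $r_q\in\RR_+$, $r_q(0)\neq0$ and
$h_q\in L$. Let $Z$ be the closure of $Z_0$ in the product topology.
Then $Z$ is a non-empty completely metrizable space.

Take $\omega=(\omega_q)\in Z$, and let $g$ be the first coordinate of
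$\omega_0$. Then the first coordinate of $\omega_q$ is $g+qg_*$ for
every $q$, since this is a closed condition which holds on $Z_0$. The
element
$$
\sum_{i=0}^k\bigl(D^i(g+qg_*)\bigr)y_i=q+\sum_{i=0}^k(D^ig)y_i
$$
is invertible when $q$ is large. For such $q$, the point $\omega_q$
satisfies (B1) and (B2) with some $N$. Hence $Z$ is the union of the
countably many closed sets
$$
Z_{q,N}=\{\omega\in Z:\ \omega_q\in\overline{\Omega_N}\}.
$$
By the Baire theorem, some $Z_{q,N}$ contains a non-empty relatively
open subset $U$ of $Z$. Fix these $q$ and $N$, and fix a point
$\omega\in U\cap Z_0$ of the form (\ref{fam}).

By Lemma~\ref{large}, there are $C_N$-large triples
$(r^{(l)},g^{(l)},h^{(l)})$ such that
$$
\Phi(r^{(l)},g^{(l)},h^{(l)})\to\Phi(r_q,\,g+qg_*,\,h_q)
\quad\text{as}\ \ l\to\infty.
$$
In particular, $g^{(l)}-qg_*\to g$. Define $\omega^{(l)}\in Z_0$ by
making three replacements in (\ref{fam}): $g$ by $g^{(l)}-qg_*$, $r_q$
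by $r^{(l)}$ and $h_q$ by $h^{(l)}$. The $r_p$ and $h_p$ with
$p\neq q$ are left unchanged. Then $\omega^{(l)}_q\to\omega_q$ by the
choice of the triples. For $p\neq q$ we have
$\omega^{(l)}_p\to\omega_p$, because $\Phi(r_p,\,\cdot\,,h_p)$ is
continuous. So $\omega^{(l)}\in U$ for large $l$, and therefore
$$
\Phi(r^{(l)},g^{(l)},h^{(l)})=\omega^{(l)}_q\in\overline{\Omega_N}.
$$
This contradicts Lemma~\ref{key} and proves Theorem~\ref{tech}.

\section{Elements commuting with their derivatives}

We need two published results. The first is due to Johnson and
Sinclair \cite{js}. The second is due to Thomas \cite{th93}, see also
\cite[Section~5.2]{dal}; for commutative algebras it goes back to
Johnson \cite{joh}.

\begin{thmJS}
Every derivation on a semisimple Banach algebra is continuous.
\end{thmJS}

\begin{thmT}
Let $D$ be a derivation on a Banach algebra $A$. Then there are only
finitely many primitive ideals $P$ of $A$ with $D(P)\not\subseteq P$,
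and each of them has finite codimension in $A$.
\end{thmT}

The following reduction is of the kind used in \cite{joh,th93}.

\begin{lemma}\label{red}
If Theorem~{\rm\ref{main}} is false, then there exist a non-zero
unital Banach algebra $A$ whose invertible elements are dense, a
derivation $D$ on $A$, and a quasinilpotent $z\in A$ such that $Dz$ is
invertible and commutes with $z$.
\end{lemma}

\begin{proof}
Let $(A,D,a)$ be a counterexample to Theorem~\ref{main} and put
$c=Da$. Adjoining an identity and setting $D1=0$, we may assume that
$A$ is unital. Recall that the spectrum $\sigma(x)$ of $x\in A$ is the
union of the spectra of $x+P$ in $A/P$ over all primitive ideals $P$.

If $P$ is primitive and $D(P)\subseteq P$, then $D$ induces a
derivation on the semisimple Banach algebra $A/P$. It is bounded by
Theorem~JS, so $c+P$ is quasinilpotent by Theorem~KS. Together with
Theorem~T this has two consequences.
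\begin{itemize}
\item[{\bf (R1)}] The set $\sigma(c)$ is finite.
\item[{\bf (R2)}] If $c$ is invertible, then every element of $A$ has
finite spectrum.
\end{itemize}
For (R2), note that no primitive ideal is then invariant under $D$. Sothere are finitely many primitive ideals, all of finite codimension.

Next let $e\neq0$ be an idempotent commuting with $a$ and $c$. The
formula $D_ex=e(Dx)e$ defines a derivation on the unital Banach
algebra $eAe$. From $De=(De)e+e(De)$ we get $e(De)e=0$, and hence
$$
D_e(ea)=e(De)ea+ece=ec.
$$
This element commutes with $ea$.

By (R1), we can take for $e$ the Riesz idempotent of $c$ associated
with the non-empty set $\sigma(c)\setminus\{0\}$. Then $ec$ is
invertible in $eAe$. Replacing $(A,D,a)$ by $(eAe,D_e,ea)$, we may
thus assume that $c$ is invertible. By (R2), $\sigma(a)$ is now
finite. We make the same replacement once more, with $e$ the Riesz
idempotent of $a$ associated with a single point
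$\lambda\in\sigma(a)$. After that $c$ is still invertible and
$\sigma(a)=\{\lambda\}$. The element $z=a-\lambda$ is quasinilpotent
and $Dz=c$. Finally, (R2) applies to the new algebra as well, so its
invertible elements are dense.
\end{proof}

\begin{lemma}\label{powers}
Let $D$ be a derivation on a unital algebra $A$ and let $z\in A$
commute with $c=Dz$. Then for $0\leq i\leq p$,
\begin{align}
&D^i(z^p)\in z^{p-i}A\cap Az^{p-i},\label{p1}\\
&D^i(z^p)\in\frac{p!}{(p-i)!}\,z^{p-i}c^i+z^{p-i+1}A.\label{p2}
\end{align}
\end{lemma}

\begin{proof}
For $j\geq1$ we have $D(z^j)=jz^{j-1}c=jcz^{j-1}$. Hence
$D(z^jA)\subseteq z^{j-1}A$ and $D(Az^j)\subseteq Az^{j-1}$, which
gives (\ref{p1}). Also $D(z^jc^i)\in jz^{j-1}c^{i+1}+z^jA$, and
(\ref{p2}) follows by induction on $i$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Assume that the theorem is false. Take $A$, $D$ and $z$ as in
Lemma~\ref{red}, put $c=Dz$, and let $m\geq1$ be given by
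Corollary~\ref{descent}. We apply Theorem~\ref{tech} with
$$
k=m,\qquad v=z^{2m},\qquad g=z^m.
$$
The element $v$ is quasinilpotent. By (\ref{p1}) and
Corollary~\ref{descent},
$$
D^iv\in z^mA\cap Az^m\subseteq\overline{v^2A}\cap\overline{Av^2}
\quad\text{for}\ \ 0\leq i\leq m,
$$
so (\ref{hyp}) holds. Corollary~\ref{descent} also gives
$g\in\overline{vA}$. By Theorem~\ref{tech}, the right ideal
$$
H=gA+(Dg)A+{\dots}+(D^mg)A
$$
is proper.

On the other hand, $z^mA\subseteq H$. Suppose that
$z^{m-i+1}A\subseteq H$ for some $i$ with $1\leq i\leq m$. Since
$D^i(z^m)\in H$, (\ref{p2}) shows that $z^{m-i}c^i\in H$. As $c$ is
invertible, $z^{m-i}A\subseteq H$. After $m$ such steps we arrive at
$H=A$. This contradiction proves Theorem~\ref{main}.

\section{Concluding remarks}

\noindent{\bf 1.} The linear argument of Section~2 cannot give a
contradiction by itself, and the results of \cite{shk} show why. Let
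$T$ be a bounded injective quasinilpotent operator on a Banach space
$X$, satisfying the closed finite descent condition. The Volterra
operator on $C[0,1]$ is an example. By \cite[Theorems~3.2
and~5.8]{shk}, $T$ is algebraically similar to multiplication by $t$
on $E[[t]]\oplus F$, where $E=X/T(X)$ and $F$ is a direct sum of
copies of the field $\C(t)$. Transferring $d/dt$ to $X$, we obtain a
linear map $S:X\to X$ with $ST-TS=I$. Thus Theorem~KS fails for
discontinuous $S$, and the Leibniz rule for products of arbitrary
elements, used in Lemma~\ref{leib}, is indispensable.

\smallskip

\noindent{\bf 2.} Theorem~\ref{main} does not extend to Fr\'echet
algebras, even for continuous derivations: consider $d/dt$ on
$\C[[t]]$ and $a=t$. The closures of the ideals $t^n\C[[t]]$ do not
stabilize, so Corollary~\ref{descent} already fails in this example.

\smallskip

\noindent{\bf 3.} Commutativity of $a$ and $Da$ is not used in
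Sections~3 and~4. After the reduction in Lemma~\ref{red}, it serves to
produce elements $v$ and $g$ to which Theorem~\ref{tech} applies. For
a general derivation on $R^\#$, we do not know how to ensure that the
derivatives of $v$ stay in the closed left and right ideals generated
by $v$. The next case of the noncommutative Singer--Wermer conjecture
to be decided is therefore the following.

\begin{problem}
Let $R$ be a radical Banach algebra, $D$ be a derivation on $R^\#$ and
$v\in R$ belong to the closures of both $v^2R^\#$ and $R^\#v^2$. Is it
true that $D^kv\in R$ for every $k\in\zp$?
\end{problem}

\end{document}
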